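\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{addendum}{Addendum}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{examples}{Examples}
\newtheorem*{remarks}{Remarks}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\DD}{\mathbb D}
\newcommand{\D}{\mathcal D}
\newcommand{\I}{\mathcal I}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\im}{Im}

\title{Generalised intersection homology and Poincar\'e duality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{55N33, 55N20, 57Q65; 55N22, 55N30, 57N80}
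\keywords{Intersection homology, intersection bordism, intersection $K$--theory, Poincar\'e duality, general position}

\begin{document}

\begin{abstract}
We define intersection homology with coefficients in a spectrum. The groups are defined without a stratification, factor the cap product from generalised cohomology to generalised homology, and satisfy Poincar\'e duality. In particular every complex projective variety has intersection versions of mod $\ell$ $K$--theory and of Morava $K$--theory at odd primes, each with a perfect intersection pairing. For a connective spectrum the groups depend only on the topological space and are given by allowable cycles modulo allowable homologies. In general they depend also on a fundamental class.
\end{abstract}

\maketitle

\section{Introduction}

Intersection homology restores Poincar\'e duality to a singular space by factoring the cap product through groups which are dual in pairs. Goresky and MacPherson asked for an extension to generalised homology theories \cite[problem 1]{GM3}. Rourke and Sanderson \cite[section 6]{RS} compared four candidate definitions for connective theories. They sketched a proof that two of these agree and are topologically invariant. That theory depends on a presentation of the spectrum as bordism with singularities, and no duality is claimed for it.

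Several other constructions are known. Gajer \cite{Gajer} introduced intersection homotopy groups. Banagl treated rational spectra \cite{Ban1}, and his intersection spaces \cite{Ban2} give theories whose ordinary version differs from intersection homology. For complex varieties, P\u adurariu \cite{Pad} and Hone and Williamson \cite{HW} extract versions of intersection $K$--theory from a resolution of singularities.

Here we construct groups $I^pE_i(X)$ for a compact $n$--dimensional pseudomanifold $X$, a perversity $p$ and a module $E$ over a ring spectrum for which $X$ has a fundamental class. They come with maps
\[E^{n-i}(X)\longrightarrow I^pE_i(X)\longrightarrow E_i(X),\]
a Mayer--Vietoris sequence and a cone formula. They are the groups of Goresky and MacPherson when $E=H\Z$, and they are preserved by homeomorphisms which preserve the fundamental class. The main theorem is Poincar\'e duality:
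\[I^qE^\vee_{n-i}(X)\cong\operatorname{Hom}(I^pE_i(X),\Q/\Z),\]
where $q$ is complementary to $p$ and $E^\vee$ is the Pontryagin dual spectrum. For mod $\ell$ $K$--theory and Morava $K$--theory we have $E^\vee\simeq E$, and the middle groups of a complex projective variety are self-dual, whatever its singularities. For connective $E$ the definition needs no fundamental class and involves no choices. It then agrees with the second definition of \cite{RS}, whose topological invariance was left unsettled there.

The direct approach would be to apply Deligne's construction \cite{GM2} to a sheaf of spectra. This depends on the stratification: marking one point of a manifold already changes the answer for bordism. Instead we truncate the \emph{cofibre of the cap product}, which vanishes at manifold points and is interchanged with its dual by Verdier duality. The proofs are then short. There is a price. The $K$--groups are not Bott periodic and need not be those of a small resolution, and we construct an intersection pairing but no intersection product. So not every feature of intersection homology is carried over.

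Section 2 constructs perverse truncation from the topology of $X$ alone. Section 3 gives the definition and its local properties. Section 4 describes the groups by cycles, and section 5 proves duality. Section 6 contains a splitting formula and a Lefschetz theorem for intersection bordism, and section 7 discusses what remains open.

\section{Truncation without strata}

Throughout, $X$ is a compact PL pseudomanifold of dimension $n$. Thus in a triangulation every simplex lies in an $n$--simplex and every $(n-1)$--simplex lies in exactly two. A \emph{stratification} is a filtration by subpolyhedra such that each point of a $j$--dimensional stratum has a \emph{distinguished neighbourhood}, homeomorphic as a filtered space to $\R^j\times cL$, where $cL$ is the open cone on a compact stratified space. The skeleta of a triangulation are one example, with open stars as distinguished neighbourhoods. A Whitney stratification of a projective variety is another.

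A spectrum is \emph{$r$--connective} if $\pi_i=0$ for $i<r$ and \emph{$r$--truncated} if $\pi_i=0$ for $i>r$. Connective means $0$--connective. We write $\Sph$ for the sphere spectrum and $\otimes$ for the smash product.

A \emph{sheaf} is a sheaf of spectra. We use the six operations on the stable $\infty$--category of such sheaves \cite[section 5.5.5]{HA}, \cite{Volpe}. For a spectrum $N$ and a locally closed set $Z$, let $N_Z$ be the constant sheaf on $Z$ extended by zero. Put $\Gamma_Z(F)=\map(\Sph_Z,F)$, the spectrum of sections with support in $Z$. The stalk of $F$ at $x$ is $F_x$ and the \emph{costalk} is $F^x=\Gamma_{\{x\}}(F)$. Let $\omega_N=f^!N$, where $f$ maps $X$ to a point. Then
\[\pi_i\Gamma_c(U;\omega_N)=N_i(U),\qquad \pi_i\Gamma_A(\omega_N)=N_i(A)\]
for open $U$ and for compact subpolyhedra $A$. Also $\omega_N\simeq\omega_{\Sph}\otimes N$, because $\Gamma_c(U;\Sph_X)$ is a finite spectrum when $U$ is an open star.

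A sheaf is \emph{constructible} for a stratification if it is locally constant on each stratum. The following facts come from the local product structure, just as for complexes of abelian sheaves \cite[chapter V]{Borel}. The sheaves $N_X$ and $\omega_N$ are constructible. Direct and inverse images of both kinds along inclusions of unions of strata preserve constructibility. If $F$ is constructible and $U$ is a distinguished neighbourhood of a point $x$ of a $j$--dimensional stratum $\iota\colon S\to X$, then
\begin{equation}\label{local}
\Gamma(U;F)\simeq F_x,\qquad \Gamma_c(U;F)\simeq F^x\simeq\Sigma^{-j}(\iota^!F)_x .
\end{equation}

A \emph{perversity} is a function $p$ with $p(0)=p(1)=p(2)=0$ and $p(k+1)-p(k)\in\{0,1\}$. Two perversities are \emph{complementary} if $p(k)+q(k)=k-2$ for $k\ge2$. For $0\le j\le n$ put
\[a_j=n-p(n-j),\qquad c_j=a_j-j .\]
As $j$ increases by one, $a_j$ increases by $0$ or $1$ and $c_j$ decreases by $1$ or $0$. We have $a_n=n$ and $c_n=0$.

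\begin{definition}
Let $\D_{\ge0}$ be the smallest class of sheaves, closed under colimits and extensions, which contains $\Sigma^{a_d}\Sph_Z$ whenever $0\le d\le n$ and $Z\subset X$ is locally closed of covering dimension at most $d$.
\end{definition}

Any set of objects in a presentable stable $\infty$--category generates a $t$--structure in this way \cite[1.4.4.11]{HA}. Here $F\in\D_{\le0}$ if and only if $\Gamma_Z(F)$ is $a_d$--truncated for all such $Z$ and $d$. Every sheaf has a unique cofibre sequence
\[\tau_{\ge0}F\longrightarrow F\longrightarrow\tau_{\le-1}F\]
with ends in $\D_{\ge0}$ and $\D_{\le-1}=\Sigma^{-1}\D_{\le0}$. The sets $Z$ need not be polyhedral, so \emph{these truncations commute with all homeomorphisms}. They also commute with restriction to open sets, since restriction and extension by zero both preserve the generators. Gabber \cite{Gabber} defined perverse $t$--structures on arbitrary complexes of sheaves in a similar spirit.

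We need to calculate the truncations of a constructible sheaf. The following estimate does the work of general position.

\begin{lemma}\label{support}
Let $F$ be constructible, with $F^x$ $c_j$--truncated at each point of each $j$--dimensional stratum $S$. Let $Z$ be locally closed and suppose that $c_j+\dim(Z\cap S)\le r$ whenever $Z$ meets $S$. Then $\Gamma_Z(F)$ is $r$--truncated.
\end{lemma}

\begin{proof}
The sheaf $\Sph_Z$ has a finite filtration with quotients $\Sph_{Z\cap S}$. So we may assume that $Z$ lies in one stratum $\iota\colon S\to X$, of dimension $j$. Let $e=\dim Z$. We have $\Gamma_Z(F)=\Gamma_Z(\iota^!F)$. By \eqref{local}, the restriction of $\iota^!F$ to a Euclidean chart $V\subset S$ is constant, with some $a_j$--truncated value $N$. It is therefore the sheaf $\Sigma^{-j}\omega_N$ of $V$. For open $W\subset V$ this gives
\[\Gamma_{Z\cap W}(\iota^!F)\simeq\Sigma^{-j}\map\bigl(\Gamma_c(Z\cap W;\Sph),N\bigr).\]
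The one-point compactification of $Z\cap W$ has covering dimension at most $e$. On such a space the sections of a connective sheaf are $(-e)$--connective \cite[7.2.3.6]{HTT}. Hence $\Gamma_c(Z\cap W;\Sph)$ is $(-e)$--connective, and the displayed spectrum is truncated at $a_j+e-j=c_j+e\le r$. By descent $\Gamma_Z(\iota^!F)$ is a limit of such spectra, and limits preserve this bound.
\end{proof}

\begin{proposition}\label{criterion}
Let $F$ be constructible for some stratification. For $x\in X$ let $j$ denote the dimension of the stratum containing $x$.
\begin{enumerate}
\item $F\in\D_{\ge0}$ if and only if $F_x$ is $a_j$--connective for all $x$.
\item $F\in\D_{\le0}$ if and only if $F^x$ is $c_j$--truncated for all $x$.
\item The truncations of $F$ are constructible for the same stratification.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume the stalk condition and triangulate $X$ compatibly with the strata. Then $F$ has a finite filtration with quotients $N_\sigma$, where $\sigma$ is an open $d$--simplex in a stratum of dimension $j\ge d$ and $N$ is $a_j$--connective. Since $a_j\ge a_d$, the sheaf $N_\sigma$ is built from $\Sigma^{a_d}\Sph_\sigma$ by colimits. So $F\in\D_{\ge0}$.

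Assume the costalk condition and let $\dim Z\le d$. If $Z$ meets a $j$--dimensional stratum in dimension $e$, then $e\le\min(j,d)$ and
\[c_j+e\le c_e+e=a_e\le a_d.\]
Lemma \ref{support} shows that $F\in\D_{\le0}$.

Give the locally constant sheaves on each $j$--dimensional stratum the Postnikov $t$--structure shifted by $a_j$. The gluing theorem \cite[1.4.10]{BBD} assembles these into a $t$--structure on constructible sheaves, whose two halves are detected by the functors $\iota^*$ and $\iota^!$. Thus every constructible $F$ lies in a cofibre sequence $F'\to F\to F''$ of constructible sheaves, in which $F'$ satisfies the stalk condition and $\Sigma F''$ the costalk condition. We have just shown that $F'\in\D_{\ge0}$ and $F''\in\D_{\le-1}$. By uniqueness these are the truncations of $F$. This proves (3) and the remaining implications.
\end{proof}

\section{Generalised intersection homology}

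Let $R$ be a homotopy commutative ring spectrum and $E$ an $R$--module; a module structure up to homotopy is enough. A class $z\in R_n(X)$ is represented by a map $\Sigma^n\Sph_X\to\omega_R$. Smashing with $E$ and multiplying gives a map
\[u\colon\Sigma^nE_X\longrightarrow\omega_E,\]
which induces cap product with $z$ on global sections. Let $C$ be its cofibre. It is constructible for every stratification.

We call $z$ a \emph{fundamental class} if its image in $R_n(X,X-x)\cong\pi_0R$ is a unit for a dense set of manifold points $x$. On the open set of all manifold points, $u$ is a map of locally constant sheaves, so it is then an equivalence throughout that set. In particular $C$ vanishes off the $(n-2)$--skeleton of any triangulation.

\begin{examples}\leavevmode
\begin{enumerate}
\item An orientation of $X$ is a fundamental class for $H\Z$.
\item If $X$ is a complex projective variety and $Y\to X$ is a resolution, the image of $[Y]$ is a fundamental class for $MU$, and so for every complex oriented theory. For $KU$ it is independent of the resolution. This follows from Riemann--Roch \cite{BFM}, since $Rg_*\mathcal O=\mathcal O$ for a birational morphism $g$ of smooth projective varieties.
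\item A Witt space has Siegel's fundamental class for $KO[\frac12]$ \cite{Siegel}.
\end{enumerate}
\end{examples}

\begin{definition}
For any $z\in R_n(X)$ and any open $U\subset X$ put
\[\I=\I^p_E=\fib\bigl(\omega_E\to C\to\tau_{\le-1}C\bigr),\qquad I^pE_i(U)=\pi_i\Gamma_c(U;\I).\]
\end{definition}

We write $G/F$ for the cofibre of a given map $F\to G$. By construction $u$ factors as
\begin{equation}\label{factor}
\Sigma^nE_X\longrightarrow\I\longrightarrow\omega_E,\qquad \I/\Sigma^nE_X\in\D_{\ge0},\quad \omega_E/\I\in\D_{\le-1}.
\end{equation}
These conditions determine $\I$. Indeed, for any such factorisation the octahedral axiom identifies the two cofibres with the two truncations of $C$. This is the usual factorisation of a map associated with a $t$--structure \cite{FL}. It extends the familiar description of the rational intersection complex as a perverse image of the constant sheaf in the dualising complex.

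\begin{theorem}\label{basic}\leavevmode
\begin{enumerate}
\item Cap product with $z$ factors as $E^{n-i}(X)\to I^pE_i(X)\to E_i(X)$. Both maps are isomorphisms if $u$ is an equivalence, for example if $X$ is a topological manifold and $z$ is a fundamental class.
\item The groups $I^pE_*(U)$ have a Mayer--Vietoris sequence for open sets.
\item A homeomorphism $X\to X'$ which takes $z$ to $z'$ gives an isomorphism $I^pE_*(X)\cong I^pE_*(X')$.
\item If $E$ is connective then $\I\simeq\tau_{\ge0}\omega_E$. The groups are then independent of $R$ and $z$, and are functorial for all homeomorphisms and all maps of connective spectra.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) follows from \eqref{factor}, and (2) holds because compactly supported sections form a cosheaf. Part (3) holds because the construction uses only the topology of $X$ and a representative of $z$, and homotopic representatives give equivalent sheaves.

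If $E$ is connective then $\Sigma^nE_X\in\D_{\ge0}$, because $a_n=n$. By \eqref{factor} we get $\I\in\D_{\ge0}$ and $\omega_E/\I\in\D_{\le-1}$. This proves (4).
\end{proof}

Taking $R=\Sph$ and $z=0$, we see that every connective spectrum has an intersection theory on every $X$, oriented or not. At manifold points $\omega_E$ already lies in $\D_{\ge0}$, so there $\I=\omega_E$.

\subsection*{Local calculation}

By proposition \ref{criterion}, $\I$ is constructible for every stratification. Let $U$ be a distinguished neighbourhood of a point $x$ in a stratum $S$ of dimension $j$ and codimension $k\ge2$, and put $c=c_j=k-p(k)$. There is a cofibre sequence
\[\Gamma_c(U-S;\I)\longrightarrow\Gamma_c(U;\I)\longrightarrow\Sigma^{-j}\I_x.\]
Pulling it back along the map $\Sigma^kE\to\Sigma^{-j}\I_x$ from \eqref{factor} gives a cofibre sequence $\Gamma_c(U-S;\I)\to P\to\Sigma^kE$. When $z$ is a fundamental class, $P$ is the result of killing the fundamental class of the link.

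\begin{proposition}[Cone formula]\label{cone}
The group $I^pE_i(U)$ is $\pi_iP$ for $i<c-1$, the image of $\pi_iP\to\pi_iE$ for $i=c-1$, and $\pi_iE$ for $i\ge c$. If $E$ is connective, it is $I^pE_i(U-S)$ for $i<c-1$ and $\pi_iE$ for $i\ge c-1$.
\end{proposition}

\begin{proof}
Consider $P\to\Gamma_c(U;\I)\to\Gamma_c(U;\omega_E)\simeq E$. By \eqref{local}, \eqref{factor} and proposition \ref{criterion}, the cofibre of the first map is $c$--connective and that of the second is $(c-1)$--truncated. This gives the first statement.

If $E$ is connective then $\pi_iP=I^pE_i(U-S)$ for $i\le k-2$, and $c\le k$. Also $I^pE_i(U)\to\pi_iE$ is onto for all $i$, because it is an isomorphism for a small ball of manifold points in $U$.
\end{proof}

Suppose that $z$ is a fundamental class and that $X$ has isolated singularities. Then $C$ is supported on a finite set, and the same argument applies globally. With $c=n-p(n)$ we get
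\begin{equation}\label{isolated}
I^pE_i(X)=\begin{cases}E^{n-i}(X)&i<c-1,\\ \im\bigl(E^{n-i}(X)\to E_i(X)\bigr)&i=c-1,\\ E_i(X)&i\ge c.\end{cases}
\end{equation}

\section{Cycles and general position}

Let $K$ be a triangulation of $X$. For $i\in\Z$ put
\[d_{i,j}=\max\bigl(-1,\min(j,\,i-c_j)\bigr)\quad(0\le j\le n),\qquad d_{i,-1}=-1.\]
Each difference $d_{i,j}-d_{i,j-1}$ is $0$ or $1$. Let $Q_i$ be the full subcomplex of the first derived of $K$ spanned by the barycentres of the $j$--simplexes, for those $j$ at which the difference is $1$.

If $j>0$ and $c_{j-1}=c_j+1$, this condition on $j$ says $i\ge c_j$. Otherwise it says $i\ge a_j$. Hence $Q_i\subset Q_{i+1}$, with $Q_i=\emptyset$ for $i<0$ and $Q_i=X$ for $i\ge n$. These are the basic sets of \cite{GM1}, and the complexes $K_i^\pi$ of \cite{RS} for the permutation $\pi$ belonging to $p$.

A closed $j$--simplex of $K$ meets $Q_i$ in dimension $d_{i,j}$. It meets the full subcomplex $Q_i'$ on the remaining barycentres in dimension $j-d_{i,j}-1$. Pushing along join lines deforms $X-Q_i$ onto $Q_i'$, preserving each closed simplex of $K$.

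\begin{lemma}\label{position}
Let $F$ be constructible for the skeleta of $K$.
\begin{enumerate}
\item If $F\in\D_{\le0}$ and $Z\subset Q_i$ is locally closed, then $\Gamma_Z(F)$ is $i$--truncated.
\item If $F\in\D_{\ge0}$, then $\Gamma(X-Q_i;F)$ is $(i+1)$--connective.
\end{enumerate}
\end{lemma}

\begin{proof}
If $Q_i$ meets an open $j$--simplex, it does so in dimension at most $i-c_j$. So (1) follows from lemma \ref{support}.

For (2), filter by skeleta to reduce to $F=N_\sigma$, with $\sigma$ an open $j$--simplex and $N$ $a_j$--connective. Then $\Gamma(X-Q_i;F)$ is the $N$--cohomology spectrum of the pair
\[(\bar\sigma-Q_i,\ \partial\sigma-Q_i)\simeq(\bar\sigma\cap Q_i',\ \partial\sigma\cap Q_i').\]
If $d_{i,j}=j$ this pair is empty. Otherwise $d_{i,j}\ge i-c_j$. The pair has dimension $j-d_{i,j}-1$, so the spectrum has no homotopy below degree
\[a_j-(j-d_{i,j}-1)=c_j+d_{i,j}+1\ge i+1.\qedhere\]
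\end{proof}

Part (2) also holds for a locally finite triangulation of an open subset of $X$. Each layer of the skeletal filtration then contributes a product of the spectra above, and products preserve connectivity.

Define
\[T_r=\fib\bigl(\Gamma(X;\omega_E)\to\Gamma(X-Q_r;C)\bigr).\]
An element of $\pi_iT_r$ is represented by an $i$--cycle of $X$ together with an expression of that cycle, away from $Q_r$, as the cap product of a cocycle with $z$.

\begin{theorem}\label{cycles}
For every $E$ and $z$,
\[I^pE_i(X)\cong\im(\pi_iT_i\to\pi_iT_{i+1}).\]
If $E$ is connective then also
\[I^pE_i(X)\cong\im\bigl(E_i(Q_i)\to E_i(Q_{i+1})\bigr).\]
\end{theorem}

\begin{proof}
Take $G=\Sigma^nE_X$ for the first statement and $G=0$ for the second. In either case we have constructible sheaves $G\to\I\to\omega_E$ with $\I/G\in\D_{\ge0}$ and $\omega_E/\I\in\D_{\le-1}$. For $F=\I$ or $\omega_E$ put
\[T_r(F)=\fib\bigl(\Gamma(X;F)\to\Gamma(X-Q_r;F/G)\bigr).\]
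Then $T_r(\omega_E)$ is $T_r$ in the first case and $\Gamma_{Q_r}(\omega_E)$ in the second.

The cofibre of $T_r(\I)\to\Gamma(X;\I)$ is $\Gamma(X-Q_r;\I/G)$, which is $(r+1)$--connective by lemma \ref{position}. So $\pi_iT_{i+1}(\I)=I^pE_i(X)$, and $\pi_iT_i(\I)$ maps onto this group.

The cofibre of $T_r(\I)\to T_r(\omega_E)$ is $\Gamma_{Q_r}(\omega_E/\I)$, which is $(r-1)$--truncated. So this map is bijective on $\pi_i$ for $r=i$ and injective on $\pi_i$ for $r=i+1$. Thus $\pi_iT_i(\omega_E)\to\pi_iT_{i+1}(\omega_E)$ is a surjection onto $I^pE_i(X)$ followed by an injection.
\end{proof}

For ordinary homology the second image is intersection homology, by \cite[section 3]{GM1} or \cite[2.1 and 3.3]{RS}. Their arguments apply to any coefficient group. So our groups extend those of Goresky and MacPherson. For a general connective spectrum the second image is definition (2) of \cite[section 6]{RS}, which is therefore topologically invariant. The same method deals with their definition (1).

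\begin{addendum}
For any spectrum $E$, the homology of the chain complex with $i$th term $E_i(Q_i,Q_{i-1})$ is a topological invariant of $X$.
\end{addendum}

\begin{proof}
Let $Z_i=Q_i-Q_{i-1}$, so that
\[\Gamma_{Z_i}(F)=\fib\bigl(\Gamma(X-Q_{i-1};F)\to\Gamma(X-Q_i;F)\bigr).\]
For constructible $F$, lemma \ref{position} shows that this is $i$--connective if $F\in\D_{\ge0}$ and $i$--truncated if $F\in\D_{\le0}$. Hence the complex $\pi_i\Gamma_{Z_i}(\omega_E)=E_i(Q_i,Q_{i-1})$ is unchanged when $\omega_E$ is replaced by $F_0=\tau_{\le0}\tau_{\ge0}\omega_E$. Each $\Gamma_{Z_i}(F_0)$ has homotopy only in degree $i$, so the complex computes $\pi_*\Gamma(X;F_0)$. This depends only on the topology of $X$.
\end{proof}

We can now dispense with the triangulation. Fix a stratification. Call a compact set \emph{$i$--allowable} if it meets each $j$--dimensional stratum in covering dimension at most $i-c_j$, where a negative bound means that the intersection is empty. Since $c_j$ does not increase with $j$, the set $Q_i$ is $i$--allowable for any compatible triangulation. For a compact set $A$ write $E_i(A)=\pi_i\Gamma_A(\omega_E)$; this is Steenrod homology.

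\begin{theorem}[General position]\label{general}
Let $E$ be connective. Consider pairs $(A,\xi)$ with $A$ $i$--allowable and $\xi\in E_i(A)$. Identify two pairs if their classes become equal in an $(i+1)$--allowable set containing both. The result is $I^pE_i(X)$. Every pair is equivalent to one carried by $Q_i$, for any compatible triangulation.
\end{theorem}

\begin{proof}
If $A$ is $r$--allowable then $\Gamma_A(\omega_E/\I)$ is $(r-1)$--truncated, by lemma \ref{support}. So $\pi_i\Gamma_A(\I)\to E_i(A)$ is bijective for $r=i$ and injective for $r=i+1$. The first fact sends each pair to an element of $I^pE_i(X)$. The second shows that identified pairs have the same image. By the proof of theorem \ref{cycles}, every element comes from $Q_i$.

Suppose that two pairs have the same image, and let $A$ be the union of their carriers. Choose a locally finite triangulation of $X-A$ compatible with the strata. Let $B$ be the union of $A$ and the $(i+1)$st basic set of this triangulation. Then $B$ is compact, and it is $(i+1)$--allowable by the countable sum theorem for dimension. By lemma \ref{position}(2), $\Gamma(X-B;\I)$ is $(i+2)$--connective. Hence $\pi_i\Gamma_B(\I)\to I^pE_i(X)$ is injective, and the two classes agree in $E_i(B)$.
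\end{proof}

\section{Poincar\'e duality}

Let $J$ be $\Q/\Z$ or $\Q$. Since $J$ is injective, there is a spectrum $\Sph^\vee$ such that $N^\vee=\map(N,\Sph^\vee)$ satisfies
\[\pi_iN^\vee=\operatorname{Hom}(\pi_{-i}N,J)\]
for every spectrum $N$ \cite{BC}. The dual of an $R$--module is an $R$--module. On a closed $R$--oriented $n$--manifold, Poincar\'e duality identifies $E^\vee_{n-i}$ with $\operatorname{Hom}(E_i,J)$. This is the statement which extends to singular spaces.

\begin{maintheorem}\label{main}
Let $X$ be a compact $n$--dimensional PL pseudomanifold with a fundamental class $z\in R_n(X)$. Let $E$ be any $R$--module and let $p,q$ be complementary perversities. Then for all $i$
\[I^qE^\vee_{n-i}(X)\cong\operatorname{Hom}\bigl(I^pE_i(X),J\bigr).\]
If either of two classes comes from cohomology, their pairing is, up to the usual sign, the Kronecker pairing with the image of the other in homology.
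\end{maintheorem}

The theorem comes from a duality of sheaves. Put $\DD F=\Sigma^n\mathcal Hom(F,\omega_{\Sph^\vee})$, so that
\begin{equation}\label{verdier}
\Gamma(U;\DD F)\simeq\Sigma^n\Gamma_c(U;F)^\vee
\end{equation}
for open $U$. Fix a triangulation. The functor $\DD$ preserves constructibility, since it takes $N_\sigma$ to the direct image of a constant sheaf on the open simplex $\sigma$. For constructible $F$ we have
\begin{equation}\label{exchange}
(\DD F)_x\simeq\Sigma^n(F^x)^\vee,\qquad (\DD F)^x\simeq\Sigma^n(F_x)^\vee .
\end{equation}
The first equivalence follows from \eqref{local} and \eqref{verdier}, and the second from adjunction.

\begin{lemma}\label{symmetric}
The functor $\DD$ takes the cap product map $u_E\colon\Sigma^nE_X\to\omega_E$ to the cap product map $u_{E^\vee}\colon\Sigma^n(E^\vee)_X\to\omega_{E^\vee}$.
\end{lemma}

\begin{proof}
Recall that $\omega_N=\omega_{\Sph}\otimes N$. Evaluation $E\otimes E^\vee\to\Sph^\vee$ therefore gives maps
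\[\Sigma^n(E^\vee)_X\longrightarrow\DD\omega_E,\qquad \omega_{E^\vee}\longrightarrow\DD(\Sigma^nE_X).\]
On an open star $U$, the first is the suspended dual of $U_+\otimes E\to E$, which is an equivalence because $U$ is contractible. The second is the adjunction equivalence
\[\map\bigl(\Gamma_c(U;\Sph_X),E^\vee\bigr)\simeq\bigl(\Gamma_c(U;\Sph_X)\otimes E\bigr)^\vee.\]
So both maps of sheaves are equivalences.

Under these identifications, each of $\DD u_E$ and $u_{E^\vee}$ is adjoint to a composite
\[\Sigma^n\Sph_X\otimes E\otimes E^\vee\xrightarrow{\ z\ }\omega_{\Sph}\otimes R\otimes E\otimes E^\vee\longrightarrow\omega_{\Sph}\otimes\Sph^\vee .\]
For $\DD u_E$ the ring acts on $E$ before evaluation, and for $u_{E^\vee}$ it acts on $E^\vee$. These agree by the definition of the dual module.
\end{proof}

\begin{proof}[Proof of the main theorem]
Let $\I=\I^p_E$, and write $C'=\I/\Sigma^nE_X$ and $C''=\omega_E/\I$ for the two $p$--truncations of $C$. Apply $\DD$ to \eqref{factor}. By lemma \ref{symmetric} we obtain a factorisation
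\[\Sigma^n(E^\vee)_X\longrightarrow\DD\I\longrightarrow\omega_{E^\vee}\]
of $u_{E^\vee}$, whose successive cofibres are $\Sigma\DD C''$ and $\Sigma\DD C'$. We use proposition \ref{criterion} to check that they satisfy the conditions of \eqref{factor} for the perversity $q$.

Let $x$ lie in an open simplex of codimension $k$. If $k\le1$ then $C$ vanishes near $x$, because $z$ is a fundamental class. Truncation is local, so $C'$ and $C''$ vanish near $x$ too, and there is nothing to check.

Suppose that $k\ge2$. The costalk $(C'')^x$ is $(k-p(k)-1)$--truncated. By \eqref{exchange}, the stalk of $\Sigma\DD C''$ has no homotopy below degree
\[n+1-(k-p(k)-1)=n-q(k).\]
The stalk $C'_x$ is $(n-p(k))$--connective. So the costalk of $\Sigma\DD C'$ has no homotopy above degree
\[n+1-(n-p(k))=k-q(k)-1.\]
These are exactly the required conditions. By the uniqueness of the factorisation,
\[\DD\I^p_E\simeq\I^q_{E^\vee}.\]
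Now take $U=X$ in \eqref{verdier} and apply $\pi_{n-i}$. The statement about the Kronecker pairing holds because the equivalence interchanges the two maps of \eqref{factor}.
\end{proof}

\begin{corollary}\label{selfdual}
Let $E$ be $KU/\ell$ for an integer $\ell\ge2$, or $KU\otimes\Q$, with $R=KU$. Alternatively let $E=R$ be a Morava $K$--theory at an odd prime. If $X$ has a fundamental class for $R$ and $p,q$ are complementary, there is a perfect pairing
\[I^pE_i(X)\times I^qE_{n-i}(X)\longrightarrow\pi_0E .\]
If $X$ has a stratification with strata of even codimension, we may take both $p$ and $q$ to be the lower middle perversity. This applies to every complex projective variety.
\end{corollary}

\begin{proof}
Take $J=\Q$ for $KU\otimes\Q$ and $J=\Q/\Z$ otherwise. In each case $\pi_*E^\vee$ is free over $\pi_*E$ on a generator of degree zero. This generator gives an equivalence of $R$--modules $E\to E^\vee$. For $KU/\ell$ it is obtained by extending the map $KU\to E^\vee$ over the cofibre of multiplication by $\ell$.

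By theorem \ref{cycles} the groups are finite, or finite dimensional over $\Q$. So the main theorem gives a perfect pairing into $J$. For Morava $K$--theory the sheaves and maps in \eqref{factor} can be taken to be modules over the connective cover of $E$, and truncation preserves such modules, so the groups are killed by the prime. For $KU/\ell$ the pairing of sheaves is handled as follows. The sheaves are modules over the connective cover $ku$, and by theorem \ref{cycles} each group is a subquotient of the homotopy of a spectrum $T_r$. This spectrum has the form $M/\ell$ for a $KU$--module $M$. Since $\pi_1(KU/\ell)=0$, multiplication by $\ell$ is null on the $KU$--module $KU/\ell$, and hence on $M/\ell=M\otimes_{KU}KU/\ell$. So the groups are killed by $\ell$. In all cases the pairing therefore takes values in $\pi_0E\subset J$.

The two middle perversities agree in even codimensions. By proposition \ref{criterion} they give the same truncations of $C$ when all strata have even codimension. A projective variety has such a stratification, and it has the fundamental class described in section 3.
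\end{proof}

\begin{remarks}
(1) For integral $K$--theory the theorem identifies the Pontryagin dual of $I^pKU_i(X)$ with the complementary intersection $K$--group with coefficients in $\Q/\Z$. No condition on torsion in the links is needed.

(2) For bordism the theorem pairs intersection bordism with the intersection theory of the dual spectrum. As \cite{RS} observes, the bordism groups of a manifold are not themselves dual in pairs.
\end{remarks}

\section{Intersection bordism}

For a bordism theory, theorem \ref{cycles} says that $I^pE_i(X)$ consists of closed $i$--manifolds mapped into $Q_i$, modulo bordisms mapped into $Q_{i+1}$. The dimension restrictions fall on the image of a cycle. In the invariant theory of \cite{RS} they fall on the inverse images of the strata, which is why that theory depends on the class of cycles used.

The groups can be calculated when the spectrum splits. Let $t(k)=\max(k-2,0)$ be the top perversity and put $p_r=\min(p+r,t)$ for $r\ge0$. Recall that $X$ is \emph{normal} if each open star in a triangulation stays connected when the $(n-2)$--skeleton is removed.

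\begin{proposition}
Let $X$ be normal and let $E$ be a connective wedge of Eilenberg--Mac\,Lane spectra, such as unoriented bordism or a rational bordism theory. Then
\[I^pE_i(X)\cong\bigoplus_{r\ge0}I^{p_r}H_{i-r}(X;\pi_rE).\]
\end{proposition}

\begin{proof}
By theorem \ref{cycles} the groups commute with wedges. So it suffices to show that $\I^p_{\Sigma^rH}\simeq\Sigma^rF$, where $H$ is the Eilenberg--Mac\,Lane spectrum of an abelian group and $F=\I^{p_r}_H$. Since $p_r\le p+r$, the sheaf $\Sigma^rF$ satisfies the stalk condition for $p$. It remains to show that $(\omega_H/F)^x$ is $(k-p(k)-r-1)$--truncated when $x$ lies in an open simplex of codimension $k$.

This holds if $p_r(k)=p(k)+r$. Otherwise $p_r(k)=t(k)$, and we show that the costalk is zero. If $k\le1$ then $x$ is a manifold point and $F=\omega_H$ nearby.

Let $k\ge2$ and let $U$ be the open star of the simplex. By proposition \ref{cone}, $\Gamma_c(U;F)\to H$ is an isomorphism on $\pi_i$ for $i\ge1$. Let $U_0$ be $U$ with the $(n-2)$--skeleton removed. The cofibre of $\Gamma_c(U_0;F)\to\Gamma_c(U;F)$ is built from spectra $\Sigma^{-j}F_y$, with $y$ in an open simplex of dimension $j\le n-2$. These are $2$--connective. Since $U_0$ is a connected manifold, $\Gamma_c(U;F)\to H$ is also an isomorphism on $\pi_i$ for $i\le0$.
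\end{proof}

No splitting is needed for the next result, which extends the Lefschetz theorem of \cite{GM2}. Let $m$ be the lower middle perversity.

\begin{theorem}
Let $E$ be connective and let $X$ be a projective variety of complex dimension $s$. Let $Y$ be a hyperplane section transverse to an algebraic Whitney stratification. Then there is a map $I^mE_i(Y)\to I^mE_i(X)$ which is bijective for $i<s-1$ and onto for $i=s-1$.
\end{theorem}

\begin{proof}
Let $\iota\colon Y\to X$ be the inclusion. Near a point of $Y$ the stratified space $X$ is a product of an open subset of $Y$ with $\R^2$. So, on constructible sheaves, $\iota^!$ preserves costalks and desuspends stalks twice. It also takes the sheaf $\omega_E$ of $X$ to that of $Y$. By proposition \ref{criterion} and theorem \ref{basic}(4), $\iota^!\I$ is the intersection sheaf of $Y$. This gives the map, with cofibre $\Gamma(X-Y;\I)$.

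On a stratum of complex dimension $e$ the stalks of $\I$ are $(s+e)$--connective. Hence the homotopy sheaf $\pi_r\I$ is supported in complex dimension at most $r-s$. Artin's vanishing theorem says that a sheaf on an affine variety, locally constant on algebraic strata, has no cohomology above the complex dimension of its support \cite[section 1]{Nori}. Therefore each Postnikov layer of $\I$ has $s$--connective sections over $X-Y$. Since $X-Y$ has finite dimension, only finitely many layers affect a given degree. So $\Gamma(X-Y;\I)$ is $s$--connective.
\end{proof}

\section{Questions about generalised intersection homology}

Sheaves of modules over a periodic spectrum admit no useful $t$--structure, as Hone and Williamson point out \cite{HW}. We truncated the underlying sheaves of spectra, and this loses periodicity. For example, let $X$ be the projective cone on an abelian surface. Its odd rational homology has rank $4$ in each of degrees $3$ and $5$, and only the degree $3$ part is in the image of the cap product. By \eqref{isolated}, $I^mKU_3(X)$ has rank $4$ while $I^mKU_5(X)$ has rank $8$.

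\begin{question}
On which classes of singular spaces does the cap product factor through a self-dual sheaf of $KU/\ell$--modules, naturally for homeomorphisms which preserve the fundamental class?
\end{question}

For the projective cone on a smooth quadric surface, \eqref{isolated} gives $I^mKU_4$ rank $5$. A small resolution has $KU_4$ of rank $6$. There is nevertheless a comparison for connective $E$. If $f\colon Y\to X$ is a small resolution, the bound on the dimensions of its fibres puts $f_*\omega_E$ in $\D_{\ge0}$ for the perversity $m$. So $E_*(Y)\to E_*(X)$ factors canonically through $I^mE_*(X)$.

\begin{question}
What are the kernel and cokernel of $MU_*(Y)\to I^mMU_*(X)$ for a small resolution $Y\to X$?
\end{question}

A theory which factors the cap product must be given a fundamental class. Its groups need not remember the class, however, and for connective spectra ours do not.

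\begin{question}
How do the intersection Morava $K$--groups of a variety depend on the resolution used to define the fundamental class?
\end{question}

\begin{thebibliography}{99}

\bibitem{Ban1} M Banagl, \emph{Rational generalized intersection homology theories}, Homology Homotopy Appl. 12 (2010)

\bibitem{Ban2} M Banagl, \emph{Intersection spaces, spatial homology truncation, and string theory}, Lecture Notes in Math. 1997, Springer (2010)

\bibitem{BFM} P Baum, W Fulton, R MacPherson, \emph{Riemann--Roch and topological $K$--theory for singular varieties}, Acta Math. 143 (1979) 155--192

\bibitem{BBD} A Beilinson, J Bernstein, P Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982)

\bibitem{Borel} A Borel et al, \emph{Intersection cohomology}, Birkh\"auser (1984)

\bibitem{BC} E\,H Brown, M Comenetz, \emph{Pontrjagin duality for generalized homology and cohomology theories}, Amer. J. Math. 98 (1976) 1--27

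\bibitem{FL} D Fiorenza, F Loregian, \emph{$t$--structures are normal torsion theories}, Appl. Categ. Structures 24 (2016) 181--208

\bibitem{Gabber} O Gabber, \emph{Notes on some $t$--structures}, in: Geometric aspects of Dwork theory, de Gruyter (2004) 711--734

\bibitem{Gajer} P Gajer, \emph{The intersection Dold--Thom theorem}, Topology 35 (1996) 939--967

\bibitem{GM1} M Goresky, R MacPherson, \emph{Intersection homology theory}, Topology 19 (1980) 135--162

\bibitem{GM2} M Goresky, R MacPherson, \emph{Intersection homology II}, Invent. Math. 72 (1983) 77--129

\bibitem{GM3} M Goresky, R MacPherson, \emph{Problems and bibliography on intersection homology}, in \cite{Borel}, 221--233

\bibitem{HW} C Hone, G Williamson, \emph{Geometric extensions}, arXiv:2309.11780

\bibitem{HTT} J Lurie, \emph{Higher topos theory}, Ann. of Math. Studies 170, Princeton (2009)

\bibitem{HA} J Lurie, \emph{Higher algebra} (2017)

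\bibitem{Nori} M Nori, \emph{Constructible sheaves}, in: Algebra, arithmetic and geometry (Mumbai, 2000), Tata Institute (2002) 471--491

\bibitem{Pad} T P\u adurariu, \emph{Intersection $K$--theory}, arXiv:2103.06223

\bibitem{RS} C Rourke, B Sanderson, \emph{Homology stratifications and intersection homology}, Geom. Topol. Monogr. 2 (1999) 455--472

\bibitem{Siegel} P\,H Siegel, \emph{Witt spaces: a geometric cycle theory for $KO$--homology at odd primes}, Amer. J. Math. 105 (1983) 1067--1105

\bibitem{Volpe} M Volpe, \emph{The six operations in topology}, arXiv:2110.10212

\end{thebibliography}

\end{document}
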